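# Soliton resolution for the Yang–Mills field on the four-dimensional wormhole

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kowalczyk and Monreal proved that the Yang–Mills kink on the 4+1-dimensional wormhole is locally asymptotically stable under small odd perturbations. We remove both the smallness and the parity assumption. Every finite-energy solution decomposes, in the energy norm, into a chain of kinks and a linear wave. In particular, the kink orbit attracts every degree-one solution with less than three times the kink energy, and this threshold cannot be raised. We also show that the position of the kink need not have a limit, finite or infinite, even for arbitrarily small perturbations.

## 1. Introduction

The spherically symmetric magnetic Yang–Mills field on the wormhole satisfies
$$u_{tt}=u_{rr}+\frac r{\rho^2}u_r+\frac{f(u)}{\rho^2},\qquad \rho=\sqrt{1+r^2},\quad f(u)=2u(1-u^2),\quad r\in\mathbb R. \tag{1}$$
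We use the variables $r$ and $x=\operatorname{arcsinh}r$ interchangeably. Thus $\rho=\cosh x$, and (1) reads $\rho^2u_{tt}=u_{xx}+f(u)$. The conserved energy is
$$E(u,u_t)=\frac12\int(\rho^2u_t^2+u_x^2+W(u))\,dx,\qquad W(u)=(1-u^2)^2 .$$
The finite-energy static solutions are $\pm1$ and $\pm H(x-c)$, where $H=\tanh$ has energy $4/3$. A solution has *degree one* if $u\to\pm1$ as $x\to\pm\infty$. The linearization at either vacuum, and its conserved norm, are
$$\rho^2v_{tt}=v_{xx}-4v,\qquad \|(v,v_t)\|_{\mathcal H}^2=\int(\rho^2v_t^2+v_x^2+4v^2)\,dx. \tag{2}$$

### Previous results

To my knowledge, the best result for (1) is that of Kowalczyk and Monreal [KM]: small odd perturbations of $H$ tend to zero on bounded sets. They conjecture informally that, without parity, the perturbation still decays locally around a moving kink $H(x-c(t))$. They envisage two scenarios: $c(t)$ converges, or the kink runs off to infinity. For the analogous wave map equation on the 2+1 wormhole, Bizoń, Jendrej and Maliborski [BJM] state asymptotic orbital stability as an open problem, and give formal and numerical evidence for expanding kink chains.

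Soliton resolution is known for equivariant Yang–Mills on flat $\mathbb R^{4+1}$, by Jendrej–Lawrie [JL] and Collot–Duyckaerts–Kenig–Merle [CDKM1]. It is also known for wave maps on the 3+1 wormhole, by Rodriguez [R]. These results do not cover (1). Here the throat destroys the sign of the flat virial identity, and, unlike in [R], the static solutions form a noncompact family.

### New results

**Theorem 1 (soliton resolution).** *Let $u$ be any finite-energy solution of (1), and let $\iota=\pm1$ be its limit at $x=+\infty$. There exist an integer $N\ge0$, $C^1$ functions $c_1(t)<\dots<c_N(t)$ defined for large $t$, and a finite-energy solution $v_L$ of (2), with the following properties. Put*
$$Q(t,x)=\iota\prod_{j=1}^NH(x-c_j(t)),\qquad g=u-Q.$$
*Then, as $t\to+\infty$,*
$$\|(g-v_L,\;u_t-\partial_tv_L)\|_{\mathcal H}\to0,\qquad c_{j+1}-c_j\to\infty,\qquad t^{-1}\cosh c_j\to0 .$$
*Moreover $E=\frac43N+\frac12\|(v_L,\partial_tv_L)\|_{\mathcal H}^2$, and for every $\kappa<1$,*
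$$\|g(t)\|_{L^\infty}+\int_{|r|\le\kappa t}(\rho^2u_t^2+g_x^2+g^2)\,dx\to0. \tag{3}$$

**Corollary 2.**

(a) *If $u$ has degree one and $E<4$, then $N=1$. Thus (3) holds with $g=u-H(x-c_1(t))$, and the perturbation scatters.*

(b) *Every odd finite-energy solution, of any size, converges in $H^1_{loc}\times L^2_{loc}$ to $(H,0)$ or $(-H,0)$. The limit is $(H,0)$ if $u$ has degree one and $E<4$.*

Part (a) proves the decay conjectured in [KM]. Part (b) contains their main theorem; their weighted $L^2$ statement follows by dominated convergence.

Call $\eta:[T,\infty)\to(0,\infty)$ *admissible* if $\eta$ is nonincreasing, $t^{1/4}\eta$ is nondecreasing, and $[\eta]^2:=\int_T^\infty\eta^2\,dt/t<\infty$. Such an $\eta$ is continuous and satisfies $\eta(T)\le[\eta]$.

**Theorem 3 (sharpness).**

(a) *There are $\varepsilon_0,C>0$ with the following property. Let $\eta$ be admissible on $[1,\infty)$ with $[\eta]\le\varepsilon_0$. Let $c\in C^2[1,\infty)$ satisfy $c(1)=0$ and $t|\dot c|+t^2|\ddot c|\le\eta$. Then there is a degree-one solution with $N=1$ such that*
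$$\|(u(1)-H,u_t(1))\|_{\mathcal H}\le C[\eta],\qquad u(t,0)=-\tanh c(t)\ \ (t\ge1),\qquad c_1(t)-c(t)\to0 .$$

(b) *For every $\varepsilon>0$ there is an odd degree-one solution with $E<4+\varepsilon$ and $N=3$. It converges locally to $-H$.*

Let $L=\log(1+\log t)$. For small $\varepsilon$, part (a) applies to $c=\varepsilon L$, $c=\varepsilon\sin L$ and $c=\varepsilon L\sin L$, with $\eta=C\varepsilon(4+\log t)^{-3/4}$. So the kink can escape, oscillate boundedly, or visit both ends infinitely often. The two scenarios of [KM] are therefore not exhaustive in the energy space. Part (b) shows that the constant $4$ in Corollary 2 cannot be increased.

### Method and credit

Reducing soliton resolution to the rigidity of non-radiative solutions is the strategy of Duyckaerts, Kenig and Merle [DKM]. In flat space, rigidity and the resonance that obstructs its proof are treated in [CDKM1, CDKM2]. We give a direct proof that also works on the wormhole. It uses the Bogomolny structure (compare [RS]), a quadratic cancellation, and a positivity argument with $r$ as the evolution variable. One virial functional in Section 4 is of the type used by Jia and Kenig [JK].

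Oscillating soliton parameters are known for flat wave maps [P] and for heat flows [GNT, SWZZ]. Our construction is different: we solve the equation sideways from the throat. None of the cited theorems is used in the proofs.

## 2. Preliminaries

We use the standard Cauchy theory of one-dimensional semilinear wave equations. This includes local existence, uniqueness in domains of dependence, and the local energy and multiplier identities. Since $\int|1-u^2||u_x|\,dx\le E$, finite-energy solutions are uniformly bounded, hence global. Their limits $\pm1$ at the two ends do not depend on time.

To treat rescalings, we also consider (1) with $\rho=\sqrt{a^2+r^2}$. The domain is $r\in J_a$, where $J_a=\mathbb R$ for $a>0$ and $J_0=(0,\infty)$. The energy is $\int e\,dr$, where
$$e=\tfrac14(\alpha_+^2+\alpha_-^2)+\frac{W(u)}{2\rho},\qquad \alpha_\pm=\rho^{1/2}(u_r\pm u_t).$$
The function $\phi=\rho^{1/2}u$ satisfies
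$$\phi_{tt}-\phi_{rr}=F_a(r,u):=\rho^{-3/2}f(u)-\rho^{1/2}V_0u,\qquad V_0=\frac{2a^2-r^2}{4\rho^4}.$$
For bounded $u$ we have $F_a=O(\rho^{-3/2})$. So we may define
$$\mathcal I_\pm[u](t,r)=\int_r^\infty F_a\big(s,u(t\mp(s-r),s)\big)\,ds,$$
which is $O(r^{-1/2})$ for $r\ge1$. Integration along characteristics gives functions $G_\pm$ such that, for every $t$ and almost every $r$,
$$(\partial_r\pm\partial_t)\phi=G_\pm(t\pm r)+\mathcal I_\pm[u]. \tag{4}$$
Along the characteristics, $\alpha_\pm\to G_\pm$ as $r\to+\infty$. By Fatou's lemma, $G_\pm\in L^2(\mathbb R)$ for finite-energy solutions.

Call a bounded continuous function $u$ on $\mathbb R\times J_a$ *non-radiative* if (4) holds in distributions with $G_\pm=0$. Such a function is $C^1$ and solves (1).

## 3. Rigidity

**Proposition 4.** *Let $a\in\{0,1\}$. A non-radiative solution with finite energy at $t=0$ is static.*

Constants in this section may depend on $u$ and on the parameter $\tau$ below. Replacing $u$ by $-u$ if necessary, assume $u(0,r)\to1$ as $r\to+\infty$.

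### Step 1. Regularity and smallness at infinity

Suppose that for $j\le k$ the derivative $\partial_t^ju$ is continuous, and is $O(r^{-j})$ for $r\ge1$. Then we can differentiate $\mathcal I_\pm$ $k$ times in $t$, and (4) gives $\nabla\partial_t^k\phi=O(r^{-1/2-k})$. By induction and the equation, $u$ is smooth and
$$|\partial_t^j\partial_r^ku|\lesssim_{j,k} r^{-j-k}\qquad(t\in\mathbb R,\ r\ge1). \tag{5}$$

Fix $\tau\ge0$ and let $\Lambda_\tau=\{|t|\le r+\tau\}$. Define
$$v=1-u,\qquad h=ru_t,\qquad q=\rho u_r-(1-u^2),$$
$$m(r)=\sup_{|t|\le r+\tau}(|v|+|h|+|q|),\qquad D(r)=\sup_{|t|\le r+\tau}r(|q_t|+|q_r|).$$
By (5), $D$ is bounded for $r\ge1$. For $(t,r)\in\Lambda_\tau$ with $r\ge1$, and any $A>0$, (5) and the local energy inequality give
$$\int_r^\infty e(t,s)\,ds\le \frac{C(\tau+A)}r+\int_A^\infty e(0,s)\,ds .$$
So the left side tends to zero as $r\to\infty$, uniformly in $\Lambda_\tau$. By (5), $re$ is uniformly Lipschitz in $\log r$. Hence $re\to0$ uniformly in $\Lambda_\tau$. Since $u$ is continuous in $t$, it follows that $m(r)\to0$.

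### Step 2. Power decay

Write $\xi=\log r$. We work on $\xi\ge\xi_0$, with $\xi_0$ so large that $r\ge1+\tau$, $m\le0.01$ and $r/\rho\ge0.99$.

The equation and the definition of $q$ give
$$q_t=\rho u_{tr}+2uu_t,\qquad \rho^2u_{tt}=\rho q_r-2uq. \tag{6}$$
Differentiating the first identity in $t$ and inserting the second, we find
$$q_{tt}-q_{rr}+\frac r{\rho^2}q_r=2u_t^2-\frac{2q^2}{\rho^2}-\frac{2q}{\rho^2}\Big[\Big(u-\frac r\rho\Big)^2+\frac{a^2}{\rho^2}\Big].$$
Therefore, in $\Lambda_\tau$,
$$S:=r^2(q_{tt}-q_{rr})+rq_r=2h^2-2q^2+O(m^3+r^{-2}). \tag{7}$$
From (6) and the definitions we also have
$$rv_t=-h,\qquad rh_t=-2q+O\big(D+(m+r^{-2})|q|\big), \tag{8}$$
$$\partial_\xi h=-\Big(\frac{2ur}\rho-1\Big)h+O(D),\qquad \partial_\xi v=-\frac{(1+u)r}\rho\,v+O(|q|). \tag{9}$$
Both damping coefficients in (9) are at least $9/10$.

**(i) The derivatives of $q$ are quadratically small.** We have
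$$(\partial_r\mp\partial_t)\big[r^{-1/2}(q_r\pm q_t)\big]=\tfrac12r^{-3/2}(q_r\mp q_t)-r^{-5/2}S .$$
Integrate to $r=\infty$ along characteristics, which stay in $\Lambda_\tau$. This gives
$$r^{-3/2}D(r)\le Y(r):=\int_r^\infty s^{-5/2}\big[\tfrac12D+C(m^2+s^{-2})\big]\,ds .$$
Hence $-(r^{1/2}Y)'\le Cr^{-2}(m^2+r^{-2})$. Since $r^{1/2}Y\to0$, we obtain
$$D(\xi)\lesssim\int_\xi^\infty e^{\xi-\xi'}m(\xi')^2\,d\xi'+e^{-2\xi}. \tag{10}$$

**(ii) The function $m$ is square integrable.** Let $m_0=(|v|+|h|+|q|)|_{t=0}$. Finite energy gives $m_0\in L^2(d\xi)$. Integrating $q_t$, $h_t$ and $v_t$ in turn over $|t|\le r+\tau\le 2r$ gives $m\lesssim m_0+D$. Since $m\to0$, (10) yields, for large $\xi$,
$$m(\xi)\le C(m_0+e^{-2\xi})+\tfrac12\int_\xi^\infty e^{\xi-\xi'}m(\xi')\,d\xi' .$$
The last operator is positive and has norm at most $1/2$ on both $L^\infty$ and $L^2$. Iteration gives $m\in L^2(d\xi)$.

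Consequently the function
$$\nu(\xi)=m(\xi)^2+\int_{\xi_0}^\infty e^{-\frac45|\xi-\xi'|}m(\xi')^2\,d\xi'+e^{-\frac45\xi}$$
is integrable. It satisfies $D\lesssim\nu$ and $\int_{\xi_0}^\xi e^{-\frac9{10}(\xi-\xi')}\nu(\xi')\,d\xi'\lesssim\nu(\xi)$. So (9) gives $|h(0,r)|\lesssim\nu$.

**(iii) A cancellation.** Define
$$\ell(r)=\frac1\pi\int_{-1}^1\Big[\frac{q(ry,r)}{\sqrt{1-y^2}}-\sqrt{1-y^2}\;r\,q_r(ry,r)\Big]dy .$$
Then $q=\ell+O(D)$ in $\Lambda_\tau$, and $\ell\to0$ at infinity. Differentiate $\ell$, and integrate by parts in $y$ the terms containing $q_t$ and $q_{rt}$. The result is
$$\partial_\xi\ell=\frac1\pi\int_{-1}^1\sqrt{1-y^2}\,S(ry,r)\,dy. \tag{11}$$
By (8), $h(ry,r)=-2\ell y+O(\nu)$. So (7) gives
$$S(ry,r)=2\ell^2(4y^2-1)+O\big((m+\nu)\nu\big).$$
Since $\int_{-1}^1(4y^2-1)\sqrt{1-y^2}\,dy=0$, the quadratic term drops out of (11):
$$|\partial_\xi\ell|\lesssim(m+\nu)\nu. \tag{12}$$

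**(iv) Closing the estimate.** For $\epsilon>0$ let $\omega=\epsilon+e^{-3\xi/4}$ and $M=1+\sup_{\xi\ge\xi_0}m/\omega<\infty$. In this paragraph $o(1)$ tends to zero as $\xi\to\infty$, uniformly in $\epsilon$.

We have $m\to0$ and $\omega(\xi')\le e^{\frac34|\xi-\xi'|}\omega(\xi)$, so $\nu\le o(1)M\omega$. Integrating (12) from infinity gives
$$|\ell(\xi)|\lesssim M\omega(\xi)\int_\xi^\infty\nu=o(1)M\omega(\xi).$$
Thus $|q|\le o(1)M\omega$. The same bound follows for $h$ and $v$, first at $t=0$ by (9), and then in $\Lambda_\tau$ by (8).

So there is $\xi_1$, independent of $\epsilon$, such that $m\le\frac12M\omega$ for $\xi\ge\xi_1$. On $[\xi_0,\xi_1]$ the ratio $m/\omega$ is bounded independently of $\epsilon$. Hence so is $M$. Letting $\epsilon\to0$ gives
$$m\lesssim r^{-3/4}. \tag{13}$$

Now (7), (10) and (11) give $D+|\ell|+|q|\lesssim r^{-3/2}$. By (8) and (9),
$$\partial_t(rh)=O(r^{-3/2}),\qquad \partial_r(rh)=2(1-ur/\rho)h+O(D)=O(r^{-3/2}).$$
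Therefore $b=\lim_{r\to\infty}r^2u_t(0,r)$ exists, and for every $\tau$,
$$r^2u_t=b+O(r^{-1/2})\quad\text{in }\Lambda_\tau\text{ as }r\to\infty. \tag{14}$$

### Step 3. The constant $b$ vanishes

The function $\psi=\rho^{1/2}u_t$ solves
$$\psi_{rr}-\psi_{tt}=V\psi,\qquad V=V_0+\frac{6u^2-2}{\rho^2}.$$
Let $K(t,r)=\{(t',s):|t'-t|\le s-r\}$. Suppose $z$ is smooth, and $\nabla^jz=O(r^{-1/2-j})$ for $j\le2$ and large $r$, uniformly in $t$. Apply d'Alembert's formula with data on a line $r=\text{const}$, and send that line to infinity. This gives
$$z(t,r)=\frac12\iint_{K(t,r)}(z_{rr}-z_{tt}). \tag{15}$$
By (5), this formula applies to $\psi$.

Suppose $b\ne0$. Reversing time if necessary, assume $b>0$. By (13), $u\ge1-C_0r^{-3/4}$ in $\Lambda_0$ for large $r$. Wherever this lower bound holds and $r$ is large, we have $V\ge\frac{15}4r^{-2}-C_1r^{-11/4}$. The function $\psi_*=\frac b2(r^{-3/2}-r^{-2})$ satisfies
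$$\psi_*''=\tfrac{15}4r^{-2}\psi_*-\tfrac{9b}8r^{-4}.$$
So we can fix $R>1$ such that the following hold for $r\ge R$:

- $z:=\psi-\psi_*>0$ and $u\ge1-C_0r^{-3/4}$ in $\Lambda_0$.
- At any point where $u\ge1-C_0r^{-3/4}$, we have $V>0$ and $V\psi_*>\psi_*''$.

We claim that $z>0$ on $\Omega=\{r\ge R,\ t\ge-r\}$. By (14), the set $\{z\le0\}\cap\Omega\cap\{t-r\le\tau\}$ is compact for each $\tau$. So if the claim fails, there is a point $(t_0,r_0)\in\Omega$ with $z\le0$ at which $t-r$ takes its least value $\tau_0>0$.

On $\Omega_0=\Omega\cap\{t-r\le\tau_0\}$ we then have $z\ge0$, hence $u_t>0$. Therefore $u(t,r)\ge u(-r,r)\ge1-C_0r^{-3/4}$ on $\Omega_0$. It follows that
$$z_{rr}-z_{tt}=Vz+(V\psi_*-\psi_*'')>0\quad\text{on }\Omega_0 .$$
Since $K(t_0,r_0)\subset\Omega_0$, (15) gives $z(t_0,r_0)>0$. This contradiction proves the claim.

Thus $u_t(t,R)$ is bounded below by a positive constant for all $t\ge0$. This is impossible because $u$ is bounded. Hence $b=0$.

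### Step 4. Conclusion

Fix $\tau$. By (13) and (14), there is $R$ such that $|V|\le4r^{-2}$ and $B:=\sup r^2|\psi|<\infty$ on $\Lambda_\tau\cap\{r\ge R\}$. On this set (15) gives
$$|\psi(t,r)|\le4B\int_r^\infty(s-r)s^{-4}\,ds=\tfrac23Br^{-2}.$$
So $B=0$.

Any cone $K(t,r)$ with $r\in J_a$ lies in some $\Lambda_\tau$, so $\psi$ vanishes on it for large radius. Formula (15) and Gronwall's inequality in the radial variable show that $\psi$ vanishes on the whole cone. Thus $u_t\equiv0$. ∎

## 4. Proof of Theorem 1 and Corollary 2

Let $u$ be a finite-energy solution, with $a=1$.

### 4.1. All local limits are static

**Lemma 5.** *Let $t_n\to\infty$ and $x_n\in\mathbb R$. Along a subsequence, $u(t_n,x_n+\cdot)$ converges locally uniformly to a finite-energy static solution. If $\cosh x_n=o(t_n)$, the convergence holds in $H^1_{loc}$, and $(\rho u_t)(t_n,x_n+\cdot)\to0$ in $L^2_{loc}$.*

*Moreover, there are $G^L,G^R\in L^2(\mathbb R)$ such that for every $\delta>0$, as $t\to\infty$,*
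$$\sup_{|r|\ge\delta t}W(u)+\int_{|r|\ge\delta t}\Big(|\alpha_+-G^L(t+r)|^2+|\alpha_--G^R(t-r)|^2+\frac{W(u)}\rho\Big)dr\to0. \tag{16}$$

*Proof.* After reflecting and passing to a subsequence, either $x_n$ converges or $x_n\to+\infty$. Set $\lambda_n=1$ in the first case and $\lambda_n=\sinh x_n$ in the second. The function
$$u_n(t,r)=u(t_n+\lambda_nt,\lambda_nr)$$
solves (1) with $a_n=1/\lambda_n\to a\in\{0,1\}$, and has energy $E$. It satisfies (4) with $G_{\pm,n}(s)=\lambda_n^{1/2}G_\pm(t_n+\lambda_ns)$.

If $\lambda_n=o(t_n)$, then $G_{\pm,n}\to0$ in $L^2_{loc}$. If $\lambda_n\to\infty$, then $G_{\pm,n}\to0$ in $L^1_{loc}$. The latter is clear when $G_\pm\in L^1\cap L^2$, and follows in general by density.

By the energy bound and Arzelà–Ascoli, a subsequence of $u_n$ converges locally uniformly on $\mathbb R\times J_a$ to a bounded function $u_\infty$. The integrals $\mathcal I_\pm[u_n]$ have uniformly small tails, so they also converge locally uniformly. Hence $u_\infty$ is non-radiative. Its energy is finite by lower semicontinuity, so it is static by Proposition 4. Furthermore, (4) shows that
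$$\alpha_\pm[u_n](0,r)-G_{\pm,n}(\pm r)\to\alpha_\pm[u_\infty](r)\quad\text{locally uniformly on }J_a. \tag{17}$$
When $x_n\to\infty$, we have $\sinh(x_n+y)/\lambda_n\to e^y$ in $C^1_{loc}$. The first two assertions follow.

For (16), run the same argument with $\lambda_n=t_n$. Then $u_n(-1,r)=u(0,t_nr)\to\iota$, so the static limit is the constant $\iota$. Put $G^R=G_-$, and define $G^L$ in the same way at the left end. The functions $G_+(t+r)$ and $G^L(t+r)$ tend to zero in $L^2(r>0)$. So (17) gives (16) on $\delta t\le r\le2t$.

On $r\ge2t$, the energy tends to zero by finite speed of propagation, and so does the $L^2$ norm of $G^R(t-r)$. The region $r\le-\delta t$ is symmetric. ∎

### 4.2. Locating the kinks

Let $\bar u(t,x)=\frac12\int_{x-1}^{x+1}u(t,x')\,dx'$, a $C^1$ function of $(t,x)$. In Lemma 5 these averages converge in $C^1_{loc}$. The average $\bar H$ is odd and has positive derivative.

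It follows, by contradiction along a sequence, that for large $t$ all zeros of $\bar u(t,\cdot)$ are simple. By (16) they lie in a region $|r|=o(t)$. By the implicit function theorem, their number $N$ is eventually constant, and they form $C^1$ curves $c_1<\dots<c_N$ with $\cosh c_j=o(t)$.

The sign of $\bar u_x$ at $c_j$ is $\iota(-1)^{N-j}$. This identifies every subsequential limit in Lemma 5, so
$$(u,\rho u_t)(t,c_j(t)+\cdot)\to\big(\iota(-1)^{N-j}H,\,0\big)\quad\text{in }H^1_{loc}\times L^2_{loc}. \tag{18}$$
Since $\bar H$ has only one zero, and that zero is simple, $c_{j+1}-c_j\to\infty$.

If $\min_j|x_n-c_j(t_n)|\to\infty$, the limit in Lemma 5 cannot be a kink, because a kink would produce a zero of $\bar u$ at bounded distance from $x_n$. The limit is therefore the vacuum with the sign of $\bar u$, which is the sign of $Q$. Together with (18), this gives $\|g(t)\|_{L^\infty}\to0$.

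### 4.3. No energy remains between the kinks

Let $\chi=\chi_0(r/t)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[-\frac14,\frac14]$, and is supported in $[-\frac12,\frac12]$. Put
$$k(t)=\int\chi\rho^2u_t^2\,dx,\qquad p(t)=\int\chi(g_x^2+4g^2)\,dx .$$
For even continuous functions $A$ and $B$, we claim that
$$\begin{aligned}\int\chi\big[A(u)u_x^2+B(u)W(u)\big]dx={}&N\int(A+B)(H)\,H'^2\,dx\\&+\int\chi\big[A(1)g_x^2+4B(1)g^2\big]dx+o(1).\end{aligned} \tag{19}$$
On the intervals $|x-c_j|\le L$ we use (18). Outside them, $Q_x$ and $1-|Q|$ are $O(e^{-2L})$ in $L^2\cap L^\infty$. There we also have, for large $t$,
$$|u|-1=(\operatorname{sgn}Q)\,g+|Q|-1,\qquad W(u)=(|u|+1)^2(|u|-1)^2 .$$
In particular $g$ is bounded in $H^1(dx)$. Since $\|g\|_{L^\infty}\to0$, letting $t\to\infty$ and then $L\to\infty$ proves (19).

By (16), $\int(1-\chi)e\,dr\to E_{rad}:=\frac14(\|G^L\|_2^2+\|G^R\|_2^2)$. Energy conservation and (19) with $A=B=1$ therefore show that
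$$k+p\to d:=2\big(E-\tfrac43N-E_{rad}\big). \tag{20}$$

To prove $d=0$, consider
$$I_1=\int\chi\rho^2u_t(u^3-u)\,dx,\qquad I_2=\int\chi\rho^2u_tu_x\tanh x\,dx .$$
By (16), the energy in $\delta t\le|r|\le t/2$ tends to zero for every $\delta>0$. Hence
$$|I_1|+|I_2|\lesssim\int_{|r|\le t/2}\rho e\,dr=o(t).$$
For the same reason, the terms of $I_1'$ and $I_2'$ that contain a derivative of $\chi$ are $o(1)$, since $\rho|\chi_t|+|\chi_x|\lesssim1$. The equation gives
$$I_1'=\int\chi\big[(3u^2-1)(\rho^2u_t^2-u_x^2)-2u^2W(u)\big]dx+o(1)=2k-2p+o(1).$$
Here we used (18), (19) and $\int(5H^2-1)H'^2dx=\int_{-1}^1(5s^2-1)(1-s^2)\,ds=0$. Similarly,
$$I_2'=-k+\frac12\int\chi\rho^{-2}\big(\rho^2u_t^2-u_x^2+W(u)\big)dx+o(1)=-k+o(1).$$
The last integral tends to zero by Lemma 5 with $x_n=0$, because the static limits satisfy $u_x^2=W(u)$ and the weight $\rho^{-2}$ decays.

Thus $(\frac12I_1+2I_2)'\to-d$, while $\frac12I_1+2I_2=o(t)$. Hence $d=0$.

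### 4.4. The linear wave

Say that a curve $(v,\dot v)$ in $\mathcal H$ has *profile* $(G^L,G^R)$ if the three functions
$$\rho^{1/2}(v_r+\dot v)-G^L(t+r),\qquad\rho^{1/2}(v_r-\dot v)-G^R(t-r),\qquad\rho^{-1/2}v$$
tend to zero in $L^2(dr)$. By (16), $\cosh c_j=o(t)$ and $k+p\to0$, the curve $(g,u_t)$ has profile $(G^L,G^R)$. This gives (3).

It remains to find a solution of (2) with the same profile. For $\varphi^L,\varphi^R\in C_c^\infty(\mathbb R)$, the function
$$\rho^{-1/2}\big(\varphi^L(t+r)-\varphi^R(t-r)\big)$$
has profile $(2(\varphi^L)',2(\varphi^R)')$. Since $V_0+4\rho^{-2}=O(t^{-2})$ on its support, it solves (2), written as a system in $\mathcal H$, up to an error of norm $O(t^{-2})$. Duhamel's formula from $t=\infty$ gives an exact solution with this profile.

A solution of (2) with profile $(G^L,G^R)$ has squared norm $\frac12(\|G^L\|_2^2+\|G^R\|_2^2)$. Derivatives of test functions are dense in $L^2$, so every profile is attained. Let $v_L$ be the solution with the profile of $(g,u_t)$. Then $(g-v_L,u_t-\partial_tv_L)\to0$ in $\mathcal H$, and $d=0$ is the energy identity. Theorem 1 is proved. ∎

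*Proof of Corollary 2.* If $u$ has different limits at the two ends, then $N$ is odd. Since $\frac43N\le E$, part (a) follows. If $u$ is odd, the zeros of $\bar u$ are symmetric, so $c_{(N+1)/2}\equiv0$. Part (b) then follows from (18). ∎

## 5. Proof of Theorem 3

### 5.1. Solving sideways from the throat

Let $T\ge1$ and $\mathcal C=\{|r|\le t-T\}$. Note that $\rho\le t$ on $\mathcal C$. For a function $U$ on $\mathcal C$, write $\tilde U=U(T+|r|,r)$ for its boundary trace, viewed as a function of $x$.

**Lemma 6.** *Let $U$ be $C^1$ on $\mathcal C$ and $C^2$ on each half $\pm r\ge0$. Assume $|U|\le1+1/t$ and $E(\tilde U,0)<\infty$. Let $\mathcal R=\rho^2U_{tt}-U_{xx}-f(U)$, extended by zero outside $\mathcal C$. Suppose*
$$\int\rho^{-2}\sup_{t\le t'\le2t}|\mathcal R(t',x)|\,dx\le\frac{\eta(t)}{t^2}\qquad(t\ge T), \tag{21}$$
*where $\eta$ is admissible and $[\eta]$ is below an absolute constant. Then there is a finite-energy solution $u$ such that $w=u-U$ satisfies*
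$$w(t,0)=0,\qquad|w|\le C\eta(t)\frac{\rho^2}{t^2}\ \text{ on }\mathcal C,\qquad\|\tilde w\|_{H^1(dx)}\le C[\eta].$$
*The constant $C$ is absolute, and the energy of $u$ is at most $E(\tilde U+\tilde w,0)$. If $U$ is odd, so is $u$.*

*Proof.* By symmetry it suffices to estimate on $r\ge0$. For $\psi=\rho^{1/2}w$, the equation becomes
$$\psi_{rr}-\psi_{tt}=\Phi:=V_0\psi-\rho^{-3/2}\big(f(U+w)-f(U)\big)+\rho^{-3/2}\mathcal R .$$
We impose $\psi=\psi_r=0$ on $r=0$. Equivalently,
$$\psi(t,r)=\frac12\iint_\Delta\Phi,\qquad\Delta=\{(t',s):0\le s\le r,\ |t'-t|\le r-s\}\subset\mathcal C. \tag{22}$$
Modify $f$ outside $[-3,3]$ so that it is odd and globally Lipschitz. Picard iteration then gives a unique $C^1$ solution on the half cone. The bounds below give $|U+w|\le3$, so the modification has no effect.

Since $-f'(u)=6u^2-2$ and $V_0\ge-\frac14\rho^{-2}$, we have, whenever $|w|\le1$,
$$|\Phi|\le(V_0+4\rho^{-2})|\psi|+\rho^{-3/2}\big[|\mathcal R|+C(|w|+t^{-1})|w|\big]. \tag{23}$$

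*Bootstrap.* Assume $|w|\le M\eta\rho^2/t^2$ on the part of the half cone where $t+r\le T_1$, with $M\eta(T)\le1$. We improve $M$ to $M/2$. Let $\delta\in(0,\frac12)$. Below, $C$ is absolute and $C_\delta$ depends only on $\delta$.

*Case $r\le(1-\delta)t$.* All times in $\Delta$ lie in $[\delta t,2t]$. On the section of $\Delta$ at radius $s$, put
$$\mu(s)=\max|w|,\qquad\Sigma(s)=\max|\mathcal R|+C\big(\mu+(\delta t)^{-1}\big)\mu .$$
By (22) and (23), $z=\rho^{1/2}\mu$ satisfies
$$z(s)\le\int_0^s(s-s')\big[(V_0+4\rho^{-2})z+\rho^{-3/2}\Sigma\big]ds' .$$
The kernel is positive, so $z$ is bounded by the solution of the corresponding equality. That solution is $\rho^{1/2}y$, where $y_{xx}=4y+\Sigma$ and $y(0)=y_x(0)=0$. Therefore
$$e^{-2x}\mu(x)\le\frac14\int_0^xe^{-2x'}\Sigma\,dx'\le C_\delta\frac{\eta(t)}{t^2}+C\int_0^x\Big(\mu+\frac1{\delta t}\Big)e^{-2x'}\mu\,dx',$$
where we used (21) on $O(\log(1/\delta))$ dyadic intervals. The bootstrap assumption gives $\mu\le\rho^2/(\delta t)^2$, so $\int_0^x(\mu+(\delta t)^{-1})\,dx'\le C_\delta$. Gronwall's inequality yields
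$$|w(t,r)|\le C_\delta\,\eta(t)\rho^2/t^2. \tag{24}$$

*Case $r>(1-\delta)t$.* We use $|\Phi|\le C\rho^{-3/2}(|w|+|\mathcal R|)$ in (22). Apply (24) where $s\le(1-\delta)t'$, and the bootstrap assumption on the remaining strip, which has width at most $\delta t'$. Apply (21) on dyadic time intervals to the term $\mathcal R$. Since $t^{1/4}\eta$ is nondecreasing, we get
$$|\psi(t,r)|\le(C_\delta+CM\delta)\int_T^{2t}\frac{\eta(t')}{\sqrt{t'}}\,dt'\le6(C_\delta+CM\delta)\,\eta(t)\sqrt t .$$
Here $t/2\le\rho\le t$. So, after enlarging the constants, $|w|\le(C_\delta+CM\delta)\eta\rho^2/t^2$.

Choose $\delta$ with $C\delta\le\frac14$, then $M=4C_\delta$, and require $[\eta]\le1/M$. The bound improves to $M/2$ in both cases. By continuity in $T_1$, it holds on the whole half cone.

*The trace.* We have $(\partial_t+\partial_r)\psi(t,r)=\int_0^r\Phi(t+r-s,s)\,ds$, and the times in this integral lie in $[t,2t]$. The bound on $w$ and (21) give
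$$|w|+\rho\,|(\partial_t+\partial_r)w|\lesssim\eta(t)\rho^2/t^2 .$$
On $t=T+r$ this gives $\int_0^\infty(\tilde w^2+\tilde w_x^2)\,dx\lesssim\int_T^\infty\eta^2\,dt/t$.

*Extension to a global solution.* The two halves join to a $C^1$ solution $u=U+w$ on $\mathcal C$. By the energy flux identity, its energy on the section $t=n$ of $\mathcal C$ equals
$$\frac12\int_{|r|\le n-T}\big(\tilde u_x^2+W(\tilde u)\big)dx .$$
Extend the data on this section by $(\tilde u,0)$ for $|r|>n-T$. The resulting global solution $u_n$ has energy $E(\tilde u,0)$, and it agrees with $u$ on $\mathcal C\cap\{t\le n\}$.

Along a subsequence, $u_n$ converges locally uniformly and its data at time $T$ converge weakly. Passing to the limit in d'Alembert's formula gives a solution that extends $u$ and has energy at most $E(\tilde u,0)$. Every step preserves oddness. ∎

### 5.2. Prescribed motion: proof of (a)

Take $T=1$ and $U=H(x-c(t))$. Then
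$$|\mathcal R|=\rho^2\,\big|\dot c^2H''(x-c)-\ddot cH'(x-c)\big|\lesssim\rho^2\eta\,t^{-2}\operatorname{sech}^2(x-c(t)).$$
Since $c$ varies by at most $1$ on $[t,2t]$, (21) holds with $C\eta$ in place of $\eta$. Let $u$ be the solution given by Lemma 6. Then $u(t,0)=-\tanh c(t)$.

We have $|c(t)|\le\eta(1)\log t$. Hence $|c(1+|r|)|\le\eta(1)|x|$, and also $|\partial_x[c(1+|r|)]|\le\eta(1)$. Thus $\|\tilde U-H\|_{H^1}\lesssim[\eta]$. Since $H$ is a critical point of the energy, $E\le\frac43+C[\eta]^2$.

Along $r=\pm t/2$ we have $u\to\pm1$, so $u$ has degree one by (16). By Corollary 2, $N=1$. Along $x=c(t)$ we have $u\to0$, so (3) gives $c_1-c\to0$.

Finally, at $t=1$ put $g_0=u-H$ and $q=u_x-(1-u^2)$. The identity
$$E=\frac43+\frac12\int(\rho^2u_t^2+q^2)\,dx$$
gives $\|\rho u_t\|_2+\|q\|_2\lesssim[\eta]$. Since $g_0'+2Hg_0=q-g_0^2$ and $g_0(0)=0$,
$$g_0(x)=\int_0^x\frac{\cosh^2y}{\cosh^2x}\,(q-g_0^2)(y)\,dy .$$
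The kernel is at most $4e^{-2|x-y|}$. A continuity argument in $x$ gives $\|g_0\|_\infty\lesssim[\eta]$. Young's inequality and the differential equation then give $\|g_0\|_{H^1}\lesssim[\eta]$. ∎

### 5.3. Three kinks: proof of (b)

Let $T$ be large. For $x\ge0$ define
$$c=\log\frac t{\log t},\qquad\zeta=x-c+\frac{r^2}{4t^2},\qquad\sigma=\frac1{1+e^{2c}}\sim\frac{\log^2t}{t^2},$$
$$\Gamma(x)=32\operatorname{sech}^2x\int_0^x\cosh^4y\,dy-2e^{2x}.$$
The growing terms in $\Gamma$ cancel, so $\Gamma$ and $\Gamma'$ are bounded on $x\ge0$. The first term of $\Gamma$ is annihilated by $\partial_x^2+f'(H)$. Hence
$$\Gamma''+f'(H)\Gamma=-12e^{2x}\operatorname{sech}^2x,\qquad\Gamma(0)=-2 .$$
Set
$$U=H(\zeta)+1-H(x)+\sigma\Gamma(x).$$
Then $U(t,0)=0$, and we extend $U$ oddly to $\mathcal C$. Since $\zeta\le x$, we have $|U|\le1+C\sigma\le1+1/t$.

*The residual.* On $x\ge0$ we have $\mathcal R=\mathcal R_1+\rho^2\ddot\sigma\,\Gamma-\mathcal R_2$, where
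$$\mathcal R_1=H'(\zeta)(\rho^2\zeta_{tt}-\zeta_{xx})+H''(\zeta)(\rho^2\zeta_t^2-\zeta_x^2+1),$$
$$\mathcal R_2=f(U)-f(H(\zeta))-f(-H(x))+\sigma\Gamma''.$$
Both $t\dot c$ and $-t^2\ddot c$ equal $1+O(1/\log t)$. Also $\zeta_x=1+r\rho/(2t^2)$ and $\zeta_{xx}=(2\rho^2-1)/(2t^2)$. So the terms $\rho^2/t^2$ cancel in both brackets of $\mathcal R_1$, and
$$|\mathcal R_1|\lesssim\frac{\rho^2}{t^2}\operatorname{sech}^2(x-c)\Big(\frac1{\log t}+\frac\rho t+\frac1\rho\Big).$$
The contribution of $\mathcal R_1$ to (21) is therefore
$$O\Big(t^{-2}\Big(\frac1{\log t}+\frac{e^c}t+e^{-c}\Big)\Big)=O\Big(\frac1{t^2\log t}\Big).$$

For $\mathcal R_2$, put $A=1+H(\zeta)$ and $B=1-H(x)$. Using $f(-1+s)=-4s+6s^2-2s^3$ and $B(2-B)=\operatorname{sech}^2x$, we find
$$\mathcal R_2=6(A-2\sigma e^{2x})\operatorname{sech}^2x+O(A^2B+\sigma A+\sigma^2).$$
On $\mathcal C$ we have $A\lesssim\sigma\rho^2$, $B\lesssim\rho^{-2}$ and $|A-2\sigma e^{2x}|\lesssim\sigma^2\rho^4$. Also $|\ddot\sigma|\lesssim\sigma^2$. Thus $|\mathcal R-\mathcal R_1|\lesssim\sigma^2\rho^2$, which contributes $O(\sigma^2\log t)$ to (21).

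So (21) holds with $\eta=C/\log t$. This function is admissible for $T\ge e^4$, and $[\eta]\to0$ as $T\to\infty$.

*The energy.* We compare $H(\tilde\zeta)$ with $H(x-c(T))$. For $0\le r\le T$, the difference and its $x$-derivative are $O(T^{-1}\rho\operatorname{sech}^2(x-c(T)))$, which has $L^2(dx)$ norm $O(1/\log T)$. For $r\ge T$, they are $O((\log r)^{-2})$. The term $\tilde\sigma\Gamma$ and its $x$-derivative are $O((T+r)^{-1})$. Hence, as $T\to\infty$,
$$\big\|\tilde U-\big(H(x-c(T))+1-H(x)\big)\big\|_{H^1(0,\infty)}\to0 .$$
It follows that $E(\tilde U+\tilde w,0)\to2(\frac43+\frac23)=4$.

For large $T$, Lemma 6 thus gives an odd solution with $E<\min(4+\varepsilon,5)$. In particular $N\le3$. Along $r=t/2$ we have $u\to1$, so the solution has degree one. On bounded sets $u\to-H$, which excludes $N=1$. Hence $N=3$. ∎
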